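# Deterministic External Graph Sketching: Spanning Forests within an Inverse-Ackermann Factor of Sorting

Claude

*Autonomous unpublished manuscript*

With randomization, the connected components and the minimum spanning forest of a graph with $V$ vertices and $E$ edges can be computed in $O(\mathrm{sort}(E))$ I/Os. Whether a deterministic algorithm can do the same has been open since 1995. The best deterministic bounds carry a doubly logarithmic overhead, which vanishes only when the average degree is polynomial in the block size $B$.

We give a deterministic algorithm that uses linear space and $O(\mathrm{sort}(E)\cdot\alpha(\lceil E/V\rceil,B))$ I/Os, where $\alpha$ is an inverse Ackermann function. This settles the question for all graphs with $E\ge V\log^*B$, and $\log^*$ can be replaced by any fixed level of the inverse Ackermann hierarchy. On sparser graphs a factor of $\alpha$ remains.

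The algorithm resembles the external graph sketching approach of Bender et al.: it feeds the edges in batches to a small summary indexed by the vertices. We replace random linear sketches by a deterministic summary, and we choose the batches so that most edges meet only one level of it. The method also improves the deterministic bounds for biconnectivity, batched union–find, and cache-oblivious minimum spanning forests.

## 1 Introduction

In external memory, the usual target for a graph algorithm is the cost of sorting its edges. Many problems meet this target once a spanning forest is available, because trees can be processed deterministically at sorting cost [CGG+95]. The spanning forest is therefore the bottleneck for connectivity, bipartiteness, biconnectivity and other problems.

Randomized algorithms find a minimum spanning forest (MSF) in $O(\mathrm{sort}(E))$ I/Os [CGG+95, ABW02], using the sampling method of Karger, Klein and Tarjan [KKT95]. Deterministic algorithms instead alternate between contracting vertices and renaming the endpoints of all edges. Each renaming costs a sort. A sequence of papers reduced the number of renamings from logarithmic to doubly logarithmic [CGG+95, KS96, MR99, ABT04, Alk10].

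Bender, Farach-Colton, Jacob, Komlós, Tench and West [BFJ+25] recently showed how sketching avoids repeated renaming. They keep a small linear sketch for each vertex and apply the edges to it in batches, each large enough to pay for a pass over the sketches. All contraction rounds then run on the sketches alone. This solves connectivity at sorting cost when $E=\Omega(V\log^2V)$. Their sketches are randomized, but the batching argument is not.

**Question 1.** *Can batched updates to a small per-vertex summary replace random sampling in external-memory spanning forest algorithms?*

**The technical challenge.** A random sample of edges is likely to contain an edge leaving a given component with many outgoing edges. A fixed sample may lie entirely inside small components, and the algorithm must then return to the input for more edges. Since we allow this to happen, we need a summary with three properties.

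1. **Reuse.** An edge should skip the levels of contraction that earlier batches have already achieved at its endpoints.
2. **Progress.** If many edges of a batch climb a level, then many more edges of the whole graph should become able to skip that level.
3. **Size.** The summary should be small enough to be read once per batch, even when the graph is sparse.

### 1.1 Overview of Results

We define *threshold sketches*, in which each vertex stores a center and a weight from which on the center may stand in for it. They are not linear sketches and do not support deletions.

Our main technical result is a transformation that turns one sketching algorithm into another with far fewer centers. Each application moves the reduction in the number of centers one level up the Ackermann hierarchy, and it adds only $O(\mathrm{sort}(E))$ to the cost. This yields a deterministic MSF algorithm with I/O cost
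$$O\big(\mathrm{sort}(E)\cdot\alpha(\lceil E/V\rceil,L)\big),\qquad\text{where } L=\min\{B,V/M\}$$
and $M$ is the size of RAM (Theorem 6.1).

**Sorting cost without randomness.** When $E\ge V\log^*L$, the factor $\alpha$ is at most 2. In this range we also attain $O((E/V)\,\mathrm{sort}(V))$, which matches the lower bound of Munagala and Ranade [MR99].

**What remains open.** We do not prove an $O(\mathrm{sort}(E))$ bound for $E=O(V)$. There we reduce the overhead from $\log\log B$ to $\alpha(1,B)$.

## 2 Preliminaries

**Graphs.** All graphs are undirected and may have loops and parallel edges. Weights are only compared and copied. We break ties by edge identifiers, so weights are distinct and the MSF is unique. An edge keeps its identity and weight when its endpoints are renamed. The input graph has no isolated vertices, so $E\ge V/2$.

A set $F$ of edges ***$x$-connects*** $u$ and $v$ if it contains a $u$–$v$ path, possibly empty, whose edges all have weight at most $x$. It ***covers*** an edge $e=(u,v)$ if it $w(e)$-connects $u$ and $v$. The MSF covers every edge. Conversely, a set $F$ that covers every edge contains the MSF, because each edge outside $F$ is a loop or the heaviest edge of a cycle.

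**External-memory model.** RAM holds $M$ words, and one I/O transfers $B$ consecutive words [AV88]. We assume that $M/B$ is at least a sufficiently large constant. Let
$$\mathrm{sort}(x)=\frac xB\max\Big\{1,\log_{M/B}\frac xB\Big\}.$$
Sorting $x$ records costs $O(1+\mathrm{sort}(x))$ I/Os. We use the facts that $\sum_i\mathrm{sort}(x_i)\le\mathrm{sort}(\sum_ix_i)$ and that $\mathrm{sort}(O(x))=O(\mathrm{sort}(x))$.

**Known tools.** The following algorithms are deterministic and use linear space. Here $n$ and $m$ count vertices and edges.

- **(T1)** A sequence of $x$ insert, find-min and delete-min operations on a priority queue costs $O(1+\mathrm{sort}(x))$ I/Os [Arg03].
- **(T2)** A *Borůvka step* costs $O(1+\mathrm{sort}(n+m))$ I/Os. It finds a set of MSF edges, contracts them, and removes loops and isolated vertices, leaving at most $n/2$ vertices [CGG+95, ABT04].
- **(T3)** The MSF can be found in $O(1+n+\mathrm{sort}(n+m))$ I/Os by a variant of Prim's algorithm [ABT04]. To apply it to a disconnected graph, join a new vertex to all others by heavy edges.
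- **(T4)** If $n\le M$, the MSF can be found in $O(1+\mathrm{sort}(n+m))$ I/Os. After $O(1)$ Borůvka steps, Kruskal's algorithm can keep its union–find structure in RAM.

Because of (T4), we assume that the input has $V>M$.

**Ackermann's function.** For integers $k\ge1$, let
$$A_0(k)=2k,\qquad A_{\ell+1}(k)=A_\ell^{(k)}(2k),$$
where the superscript denotes $k$-fold iteration. Each $A_\ell$ is increasing, and $A_{\ell+1}(k)\ge A_\ell(k)\ge2k$. We have $A_1(k)=k2^{k+1}$, so $A_2(k)$ exceeds a tower of $k$ twos. Define
$$\alpha(d,x)=\min\{\ell\ge1: A_\ell(d)\ge x\}.$$
In particular, $\alpha(d,x)\le2$ whenever $d\ge\log^*x$. The quantity $\alpha(\lceil E/V\rceil,V)$ is a variant of Tarjan's $\alpha(E,V)$ [Tar75].

## 3 Detailed Discussion of Results

Table 1 lists the deterministic bounds for connectivity and MSF. Each multiplicative overhead is understood to be at least 1.

| Algorithm | I/O cost | Sorting cost when |
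|---|---|---|
| Chiang et al. [CGG+95] | $O(\mathrm{sort}(E)\log(V/M))$ | $V=O(M)$ |
| Munagala and Ranade [MR99] (connectivity), Arge et al. [ABT04] (MSF) | $O(\mathrm{sort}(E)\log\log(VB/E))$ | $E=\Omega(VB)$ |
| Alka [Alk10] | $O(\mathrm{sort}(E)\log\log_{E/V}B)$ | $E\ge VB^{\Omega(1)}$ |
| **Theorem 6.1** | $O(\mathrm{sort}(E)\,\alpha(\lceil E/V\rceil,L))$ | $E\ge V\log^*L$ |
| Cache-oblivious, Arge et al. [ABD+07] | $O(\mathrm{sort}(E)\log\log V)$ | |
| **Cache-oblivious, Theorem 6.5** | $O(\mathrm{sort}(E)\,\alpha(\lceil E/V\rceil,V))$ | $E\ge V\log^*V$ |

*Table 1: Deterministic I/O bounds, with $L=\min\{B,V/M\}$.*

**Comparison to deterministic external-memory algorithms.** With average degree $d$, earlier algorithms reduce the number of vertices by a factor polynomial in $d$ for every $O(\mathrm{sort}(E))$ I/Os. Spending $O(\ell\,\mathrm{sort}(E))$ I/Os thus gives a reduction of $d^{2^{O(\ell)}}$. For the same cost our reduction is at least $A_\ell(d)$.

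**Comparison to external graph sketches.** The algorithms of [BFJ+25] are randomized, store $\Omega(V\log^2V)$ words, and approximate the MSF weight. On insertion-only streams, Theorem 6.2 computes the exact MSF deterministically in $O(V\log^*B)$ words. Their algorithms also handle deletions, which ours do not.

## 4 A Deterministic Sketch for Minimum Spanning Forests

This section defines the sketch, gives a basic construction, and shows how to extract from it a sparse subgraph containing the MSF. Throughout, $H=(U,S)$ is a graph with $m$ edges, and $n\ge|U|$ is an integer.

### 4.1 Threshold Sketches

**Definition 1.** A ***threshold sketch*** of $H$ is a triple $(F,c,\theta)$. Here $F\subseteq S$, every vertex $u$ has a ***threshold*** $\theta(u)\in\mathbb R\cup\{\infty\}$, and every $u$ with $\theta(u)<\infty$ has a ***center*** $c(u)\in U$. We require:

- **(S1)** If $\theta(u)<\infty$, then $F$ $\theta(u)$-connects $u$ and $c(u)$.
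- **(S2)** $F$ covers every edge $e=(u,v)$ with $w(e)<\max\{\theta(u),\theta(v)\}$.

The edges with $w(e)\ge\max\{\theta(u),\theta(v)\}$ are called ***deferred***. The number of centers is the number of distinct values of $c$.

The next lemma lets us move a deferred edge to the centers of its endpoints.

**Lemma 4.1.** *Let $F\subseteq S$. Let $H'$ be a graph on a subset of $U$, formed from some edges of $H$ by renaming each $e=(u,v)$ to $(u',v')$, where $F$ $w(e)$-connects $u$ with $u'$ and $v$ with $v'$. Let $F'$ be a set of edges of $H'$.*

1. *If $F'$ $x$-connects two vertices in $H'$, then $F\cup F'$ $x$-connects them in $H$.*
2. *If $F'$ covers an edge in $H'$, then $F\cup F'$ covers it in $H$.*

*Proof.* For the first claim, replace each edge $e=(u',v')$ of the path in $H'$ by a walk in $H$. The walk goes from $u'$ to $u$ in $F$, along $e$, and from $v$ to $v'$ in $F$. All its weights are at most $w(e)\le x$.

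For the second claim, apply the first with $x=w(e)$ to $u'$ and $v'$. Then extend the walk to $u$ and $v$ through $F$. ∎

### 4.2 Sketching the Edge List

The ***basic sketch*** has an integer parameter $K\ge1$. Remove loops and keep only the lightest edge between each pair of vertices. Every vertex then puts its $K$ lightest remaining edges into $F$, or all of them if it has fewer.

Call $u$ *full* if it has at least $K$ neighbors. For a full vertex $u$, let $\theta(u)$ be the weight of its $K$th edge, and let $N(u)$ be the set of neighbors reached by its $K$ lightest edges. All other vertices get threshold $\infty$.

Visit the full vertices in order of nondecreasing threshold. If $N(u)$ meets $N(z)$ for a previously selected vertex $z$, set $c(u)=z$ for one such $z$. Otherwise select $u$ and set $c(u)=u$.

**Lemma 4.2.** *The basic sketch is a threshold sketch with $|F|\le nK$ and at most $n/K$ centers. It can be computed in $O(1+\mathrm{sort}(m+nK))$ I/Os and $O(m+nK)$ space.*

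*Proof.* If $c(u)=z\ne u$, then $F$ joins $u$ and $z$ to a common neighbor by edges of weight at most $\theta(u)$ and $\theta(z)\le\theta(u)$. This gives (S1).

Loops are always covered. Suppose $e=(u,v)$ is not a loop and $w(e)<\theta(u)$. The lightest edge between $u$ and $v$ also has weight below $\theta(u)$, so it is in $F$. The same holds with $u$ and $v$ exchanged, which gives (S2).

Each vertex contributes at most $K$ edges to $F$. The selected vertices have disjoint sets $N(\cdot)$ of size $K$, so there are at most $n/K$ centers.

A constant number of sorts produces $F$, the thresholds, and one record for each pair $(u,y)$ with $y\in N(u)$. The record stores the position, in the visiting order, of the next full vertex whose set contains $y$. We scan the records in order of (position of $u$, $y$). A priority queue with the same keys carries messages of the form "$y$ lies in $N(z)$, and $z$ is selected."

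When the scan reaches $u$, a find-min tells whether any message is addressed to $u$. If none is, we select $u$ and send a message for every $y\in N(u)$ to the next position recorded for $y$. Otherwise we take $c(u)$ from the first message. We then forward each received message to the next position for its $y$, by merging the messages with the records of $u$.

By induction along the vertices whose sets contain $y$, vertex $u$ receives a message for $y\in N(u)$ exactly when $y$ lies in the set of an earlier selected vertex. There are $O(nK)$ queue operations, so (T1) gives the bound. ∎

### 4.3 Extracting a Certificate from the Sketch

The ***residual graph*** of a sketch has the centers as its vertices. Its edges are the deferred edges $(u,v)$, renamed to $(c(u),c(v))$. We compute its MSF $T$ and return $F\cup T$.

**Lemma 4.3.** *Given a threshold sketch of $H$ with at most $\max\{M,n/B\}$ centers, we can find a set of at most $|F|+n$ edges containing the MSF of $H$ in $O(1+\mathrm{sort}(n+m))$ I/Os.*

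*Proof.* We build the residual graph by sorting, and we find $T$ by (T3) or (T4). By (S2), $F$ covers the edges that are not deferred. By (S1) and Lemma 4.1, $F\cup T$ covers the deferred edges. Hence $F\cup T$ contains the MSF. ∎

## 5 A General Transformation for Threshold Sketches

The basic sketch spends $K$ words per vertex to reduce the number of centers by a factor $K$. In this section we obtain a much larger reduction from the same budget.

**Theorem 5.1.** *Let $\ell\ge0$ and $k\ge8$ be integers, and let $H$ have $m$ edges and at most $n$ vertices. There is a deterministic algorithm $\mathrm{Sketch}(\ell,k,n,H)$ that computes a threshold sketch of $H$ with $|F|\le2n(2k)^{10}$ and at most $n/A_\ell(k)^{10}$ centers. It uses*
$$O\big(1+(\ell+1)\,\mathrm{sort}(m+nk^{10})\big)$$
*I/Os and $O(m+nk^{10})$ space. The hidden constants do not depend on $\ell$ or $k$.*

The algorithm has two base cases.

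- If $n\le M$, it returns the MSF of $H$ as $F$, computed by (T4), with all thresholds equal to $\infty$.
- Otherwise, if $\ell=0$, it returns the basic sketch with $K=(2k)^{10}$.

Both cases satisfy the theorem. In the rest of the section, $\ell\ge1$ and $n>M$. We first discard all loops, since they are always covered.

### 5.1 Balanced Batches

List the edges at each vertex $u$ by increasing weight, and let $r_u(e)$ be the position of $e$ in this list. Give the edge $e=(u,v)$, where $u<v$, the color
$$\big(r_u(e)\bmod k^2,\ \ r_v(e)\bmod k^2\big).$$
The $k^4$ color classes are the ***batches***.

**Lemma 5.2.** *Let $Q$ be a batch, $u$ a vertex, and $I$ an interval of weights. If $u$ has $t$ incident edges with weight in $I$, then at most $2t/k^2+2$ of them lie in $Q$.*

*Proof.* These $t$ edges occupy consecutive positions in the list of $u$. If $Q$ has color $(a,b)$, then each edge of $Q$ at $u$ has a position congruent to $a$ or $b$ modulo $k^2$. ∎

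### 5.2 Sketching the Batches

For $0\le i\le k$, define $k_i$ and $n_i$ by
$$k_0=2k,\qquad k_{i+1}=A_{\ell-1}(k_i),\qquad n_i=\lfloor n/k_i^{10}\rfloor .$$
Then $k_i\ge2k$ for all $i$, and $k_k=A_\ell(k)$.

The algorithm keeps an edge set $F$ and a table with rows $0,\dots,k$. Row $i$ holds a threshold $\theta_i(u)$ for every vertex $u$, and a center $c_i(u)$ if this threshold is finite. Initially, $F$ and row 0 are the basic sketch of $H$ with $K=k_0^{10}$. All thresholds in the other rows are $\infty$.

An edge $e=(u,v)$ ***passes*** row $i$ if $w(e)\ge\max\{\theta_i(u),\theta_i(v)\}$. Its ***level*** is the highest row that it currently passes, or $-1$ if it passes none.

We process the batches one at a time. Given a batch $Q$, we discard its edges of level $-1$ and put its edges of level $i$ into a bucket $Q_i$. Then, for $i=0,\dots,k-1$ in this order, we perform ***step $i$***. The step does nothing if $Q_i$ is empty. Otherwise it has four parts.

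1. **Rename.** Let $H_i$ be the graph whose vertices are the current centers of row $i$. Its edges are the edges $(u,v)\in Q_i$, renamed to $(c_i(u),c_i(v))$.
2. **Recurse.** Compute $(F',c',\theta')=\mathrm{Sketch}(\ell-1,k_i,n_i,H_i)$, and add $F'$ to $F$.
3. **Update.** For every $u\in U$ with $\theta_i(u)<\infty$, let $x=\max\{\theta_i(u),\theta'(c_i(u))\}$. If $x<\theta_{i+1}(u)$, set $\theta_{i+1}(u)=x$ and $c_{i+1}(u)=c'(c_i(u))$.
4. **Promote.** Append to $Q_{i+1}$ the edges of $Q_i$ that are deferred in the sketch $(F',c',\theta')$ of $H_i$.

The buckets always store edges with their endpoints in $H$. Edges that reach $Q_k$ need no further work. After the last batch we return $(F,c_k,\theta_k)$.

The algorithm never needs to write down huge numbers. We show below that a row with $n_i=0$ has no centers, so $k_i$ is needed only while $k_i^{10}\le n$. Every invocation in the recursive evaluation of $A$ doubles the current value. All the needed $k_i$ are therefore found with $O(\log n)$ operations on a stack.

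**Lemma 5.3.** *The algorithm returns a threshold sketch of $H$ with $|F|\le2n(2k)^{10}$ and at most $n/A_\ell(k)^{10}$ centers.*

*Proof.* We use induction on $\ell$. Thresholds never increase, and step $i$ changes only row $i+1$. We show by induction over the steps that the following invariants hold.

- **(a)** For every $u$, we have $\theta_0(u)\le\theta_1(u)\le\dots\le\theta_k(u)$.
- **(b)** When step $i$ starts, every edge of $Q_i$ has level exactly $i$. Every edge placed in $Q_k$ passes row $k$.
- **(c)** At most $n_i$ distinct centers have ever been written to row $i$.
- **(d)** If $\theta_i(u)<\infty$, then $F$ $\theta_i(u)$-connects $u$ and $c_i(u)$.

They hold initially by Lemma 4.2. By (c), $H_i$ has at most $n_i$ vertices, so the induction hypothesis on $\ell$ applies to each recursive call.

For (a), a new value of $\theta_{i+1}(u)$ lies between $\theta_i(u)$ and the old value. It follows that an edge that passes a row passes all lower rows.

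For (b), first take an edge that was put into $Q_i$ when the batch was distributed. It still passes row $i$, and the steps before step $i$ do not change any higher row.

Now take an edge $e$ promoted to $Q_i$ in step $i-1$. For each endpoint $u$, we have $w(e)\ge\theta_{i-1}(u)$ because $e$ had level $i-1$. We also have $w(e)\ge\theta'(c_{i-1}(u))$ because $e$ was deferred. So $e$ passes row $i$ after the update. It passed no higher row before step $i-1$, and those rows are unchanged.

For (c), row 0 never changes. Each batch writes at most $n_i/A_{\ell-1}(k_i)^{10}=n_i/k_{i+1}^{10}$ distinct centers to row $i+1$. Over all batches their number is at most
$$\frac{k^4\,n}{k_i^{10}\,k_{i+1}^{10}}\le\frac n{k_{i+1}^{10}} .$$
Being an integer, it is at most $n_{i+1}$.

For (d), invariants (b) and (d) at the start of step $i$ show that $H_i$ satisfies the hypothesis of Lemma 4.1. Suppose the entry of $u$ is updated, and let $z=c_i(u)$. By (S1) for the recursive sketch and Lemma 4.1, $F\cup F'$ $\theta'(z)$-connects $z$ and $c'(z)$ in $H$. Also, $F$ $\theta_i(u)$-connects $u$ and $z$. Hence $F\cup F'$ $x$-connects $u$ with its new center.

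We now check the output. Invariants (d) and (c) for row $k$ give (S1) and the bound on the number of centers.

For (S2), let $e$ be an edge that does not pass row $k$ at the end. By (b), it never entered $Q_k$. If it was discarded at level $-1$, the basic sketch covers it. Otherwise it was in some bucket $Q_i$ with $i<k$ and was not promoted. Then $F'$ covered it in $H_i$, and Lemma 4.1 shows that $F$ covers it in $H$.

Finally, there are at most $k^5$ recursive calls. Each returns at most $2n_i(2k_i)^{10}\le2^{11}n$ edges, so
$$|F|\le n(2k)^{10}+2^{11}k^5n\le2n(2k)^{10}.\qquad∎$$

### 5.3 Bounding the I/O Cost

A single edge can take part in $k$ recursive calls. The next lemma shows that, apart from a term depending only on $n$ and $k$, the average edge takes part in barely more than one. A promotion happens only when a threshold moves past the promoted edge, and a batch contains only a small share of the edges that a threshold moves past.

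**Lemma 5.4.** *The graphs $H_i$, over all steps of all batches, have at most $(1+4/k)\,m+2nk^5$ edges in total.*

*Proof.* Each edge belongs to one batch. It enters at most one bucket when the batch is distributed, and one more for each promotion. So it suffices to show that there are at most $4m/k+2nk^5$ promotions.

Fix $i<k$. For a vertex $u$ and a batch $Q$, define
$$I(u,Q)=\big[\theta^{\mathrm{new}}_{i+1}(u),\ \theta^{\mathrm{old}}_{i+1}(u)\big),$$
where the two values are taken just after and just before step $i$ of $Q$. The interval is empty if they are equal.

Suppose $e$ is promoted in this step. By invariant (b), $e$ does not pass row $i+1$ before the step and does pass it afterward. Hence $w(e)\in I(u,Q)$ for an endpoint $u$ of $e$. We charge the promotion to $u$.

Since $\theta_{i+1}(u)$ never increases, the intervals $I(u,Q)$ of different batches are disjoint. Let $t_Q$ be the number of edges of $H$ at $u$ with weight in $I(u,Q)$. Then $\sum_Qt_Q\le\deg(u)$. By Lemma 5.2, the number of promotions charged to $u$ for this $i$ is at most
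$$\sum_Q\Big(\frac{2t_Q}{k^2}+2\Big)\le\frac{2\deg(u)}{k^2}+2k^4 .$$
Summing over the vertices and the $k$ values of $i$ gives $4m/k+2nk^5$. ∎

*Proof of Theorem 5.1.* By Lemma 5.3, it remains to bound the I/Os and the space. Define the ***size*** of a call by
$$\Phi=(1+16/k)\,m+nk^{10}=\Theta(m+nk^{10}).$$

*Sizes of the children.* A call has at most $k^5$ children. Each has parameter $k_i\ge2k$ and satisfies $n_ik_i^{10}\le n$. By Lemma 5.4 and $k\ge8$, their sizes sum to at most
$$\Big(1+\frac8k\Big)\Big(\Big(1+\frac4k\Big)m+2nk^5\Big)+nk^5\ \le\ \Big(1+\frac{16}k\Big)m+5nk^5\ \le\ \Phi .$$
So the calls at any one depth have total size at most that of the root. There are at most $\ell+1$ depths.

*Cost of one call, excluding its children.* The basic sketch and the coloring cost $O(1+\mathrm{sort}(\Phi))$ I/Os.

To distribute a batch $Q$, we make a record $(u,w(e))$ for each endpoint $u$ of each edge $e\in Q$. We sort these together with the table entries $(u,\theta_i(u))$, placing table entries first in case of ties. A scan finds, for each endpoint record, the highest $i$ with $\theta_i(u)\le w(e)$, or $-1$ if there is none. By invariant (a), the level of $e$ is the smaller of its two values. Two further sorts compute these minima and form the buckets. Distribution thus takes $O(1)$ sorts and scans of $O(|Q|+nk)$ records.

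Step $i$ touches only rows $i$ and $i+1$, the edges of $Q_i$, and the returned sketch. It takes $O(1)$ sorts and scans of $O(|Q_i|+n)$ records. We add edges to $F$ by appending them to a list, and we remove duplicates by one sort at the end.

Altogether there are $O(k^5)$ sorts and scans. By Lemma 5.4, their total length is $O(\Phi)$. The call itself therefore costs
$$O\big(k^5+\mathrm{sort}(\Phi)\big)\tag{1}$$
I/Os. This also absorbs the additive $O(1)$ in the cost of each child that is a base case. Since $n>M\ge B$, we have $k^5\le\Phi/B$, so (1) is $O(\mathrm{sort}(\Phi))$. Summing first within each depth and then over the depths gives the I/O bound.

*Space.* A call needs $O(\Phi)$ words of its own and runs one child at a time. Lemma 5.2 with $I=\mathbb R$ shows that a batch has at most $2m/k^2+n$ edges. Each child therefore has size at most $2(2m/k^2+n)+n\le\Phi/2$. The space along any path of the recursion is a geometric sum, and totals $O(\Phi)$. ∎

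## 6 Deterministic External-Memory Graph Algorithms

**Minimum spanning forest.** Recall that $L=\min\{B,V/M\}$. Given an integer $d\ge1$, set
$$k=\max\{8,\lceil d^{1/10}\rceil\},\qquad \ell=\alpha(d,L)+1 .$$
The algorithm runs in rounds $j=0,1,\dots$, where round $j$ starts with a graph on at most $n=\lfloor V/2^j\rfloor$ vertices. If $n\le M$, we finish with (T4).

Otherwise we call $\mathrm{Sketch}$ with parameters $\ell,k,n$, apply Lemma 4.3, and delete all edges outside the returned set. We then perform one Borůvka step and output the edges it contracts.

**Theorem 6.1.** *For every integer $d\ge1$, the MSF of a graph with $E$ edges and at most $V$ vertices can be computed deterministically in*
$$O\big(\alpha(d,L)\cdot\mathrm{sort}(E+dV)\big)$$
*I/Os and $O(E+dV)$ space. In particular, for $E\ge V/2$ it can be computed in $O(\mathrm{sort}(E)\cdot\alpha(\lceil E/V\rceil,L))$ I/Os and $O(E)$ space. This is $O(\mathrm{sort}(E))$ when $E\ge V\log^*L$.*

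*Proof.* We have $d\le k^{10}=O(d)$. Let $a=\alpha(d,L)\ge1$. Since $k\ge8$,
$$A_\ell(k)=A_a^{(k)}(2k)\ \ge\ A_a\big(A_1(A_1(2k))\big)\ \ge\ A_a\big(2^{2^k}\big)\ \ge\ A_a(k^{10})\ \ge\ L .$$
So each sketch has at most $n/L\le\max\{n/B,M\}$ centers, and Lemma 4.3 applies. A round deletes only edges outside the MSF and contracts only edges in it, so the output is correct. By (T2), each round halves the number of vertices.

A round leaves at most $2n(2k)^{10}+n=O(dn)$ edges. Thus $m+nk^{10}$ is $O(E+dV)$ in round 0 and $O(dV/2^j)$ in round $j\ge1$. By Theorem 5.1, a round costs $O(\ell\cdot\mathrm{sort}(m+nk^{10}))$ I/Os, apart from $O(1)$ extra I/Os in the last round. Summing the geometric series gives the first bound.

For the second bound, take $d=\lceil E/V\rceil$, so that $dV\le3E$. ∎

More generally, for each fixed $a$ the cost is $O(\mathrm{sort}(E))$ as soon as $A_a(\lceil E/V\rceil)\ge L$.

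**Insertion-only streams.** In the external semi-streaming model of [BFJ+25], edges arrive in a stream and the disk holds only $O(V\,\mathrm{polylog}\,V)$ words. We store the MSF of the edges processed so far and buffer the next $dV$ edges. When the buffer fills or the stream ends, we replace the forest by the MSF of the forest and the buffer. This is the sparsification method of Eppstein et al. [EGIN97].

**Theorem 6.2.** *For every integer $d\ge1$, the exact MSF of a stream of $N$ edge insertions on $V$ vertices can be computed deterministically in one pass, with $O(dV)$ words of disk and*
$$O\big(\alpha(d,L)\cdot\lceil N/(dV)\rceil\cdot\mathrm{sort}(dV)\big)$$
*I/Os.*

*Proof.* A discarded edge is a loop or the heaviest edge of a cycle, so it is not in the final MSF. We apply Theorem 6.1 at most $\lceil N/(dV)\rceil$ times, each time to at most $(d+1)V$ edges. ∎

Munagala and Ranade [MR99] showed that connectivity needs $\Omega((E/V)\,\mathrm{sort}(V))$ I/Os under the usual restrictions for I/O lower bounds. Treating the edge list as a stream gives an upper bound of the same form.

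**Corollary 6.3.** *The MSF can be computed deterministically in $O\big((E/V)\,\mathrm{sort}(V)\cdot\alpha(\lceil E/V\rceil,L)\big)$ I/Os.*

*Proof.* Apply Theorem 6.2 with $d=\min\{\lceil E/V\rceil,\max\{1,\log^*L\}\}$. Then $\alpha(d,L)\le\max\{2,\alpha(\lceil E/V\rceil,L)\}$ and $\lceil E/(dV)\rceil=O(E/(dV))$. Moreover, $d\le L\le V/B$, so $\mathrm{sort}(dV)=O(d\cdot\mathrm{sort}(V))$. ∎

**Connectivity, bipartiteness, biconnectivity and union–find.** These problems follow from known deterministic reductions.

**Corollary 6.4.** *Connected components, bipartiteness and biconnected components can be computed deterministically in $O(\mathrm{sort}(E)\cdot\alpha(\lceil E/V\rceil,L))$ I/Os. An offline sequence of $N\ge B$ union and find operations, with redundant unions allowed, can be answered deterministically in $O(\mathrm{sort}(N)\cdot\alpha(1,B))$ I/Os.*

*Proof.* Given a spanning forest, the Euler tour technique computes the root and depth of every vertex in $O(\mathrm{sort}(V))$ I/Os [CGG+95]. The roots label the components. The graph is bipartite exactly when every edge joins vertices whose depths have different parity, which we check by sorting.

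The Tarjan–Vishkin algorithm [TV85], implemented as in [CGG+95], finds biconnected components with $O(\mathrm{sort}(E))$ I/Os and two spanning forest computations. Both are on graphs with at most $V$ vertices and $O(E)$ edges, and we apply Theorem 6.1 to them with $d=\lceil E/V\rceil$.

Agarwal, Arge and Yi [AAY10] solve offline union–find in $O(\mathrm{sort}(N))$ I/Os plus the cost of an MSF computation on $N$ edges. Here we apply Theorem 6.1 with $d=1$, or (T4) if there are at most $M$ vertices. ∎

**Cache-oblivious algorithms.** In the ideal-cache model [FLPR99], the algorithm does not know $M$ or $B$. We make the standard tall-cache assumption $M\ge B^2$. Sorting, (T1) and (T2) then have deterministic cache-oblivious implementations with the same bounds [FLPR99, ABD+07].

We make three changes to our algorithm:

- We remove the base case $n\le M$ from $\mathrm{Sketch}$.
- We take $d=\lceil E/V\rceil$ and $\ell=\alpha(d,V)+1$.
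- In each round we keep just the edges of $F$, and we continue until no edge is left.

The resulting algorithm does not refer to $M$ or $B$.

**Theorem 6.5.** *If $M\ge B^2$, the MSF can be computed deterministically and cache-obliviously with $O(\mathrm{sort}(E)\cdot\alpha(\lceil E/V\rceil,V))$ memory transfers.*

*Proof.* Lemmas 5.3 and 5.4 and the bounds on sizes and space do not use the assumption $n>M$. The calculation in Theorem 6.1 now gives $A_\ell(k)^{10}>V$. Hence the sketch of each round has no centers, and all its thresholds are infinite. By (S2), $F$ covers every edge and so contains the MSF.

Allocate workspace on a stack, so that a call of size $\Phi$ and its descendants use a contiguous region of $O(\Phi)$ words. Fix a sufficiently small constant $\varepsilon>0$. If $\Phi\le\varepsilon M$, this region fits in the cache, and the call costs $O(1+\Phi/B)$ transfers including its descendants.

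If $\Phi>\varepsilon M$, the call's own cost is bounded by (1), which again absorbs an additive constant for each child. Every call has $n\ge1$, because empty buckets are skipped. Therefore
$$k^5\le\sqrt\Phi\le\frac{\Phi}{\sqrt{\varepsilon M}}=O(\Phi/B),$$
and the I/O bound of Theorem 5.1 follows as before.

Round $j$ works on $O(E/2^j)$ words. Once this bound drops below $\varepsilon M$, all remaining rounds run in the cache. The costs of the earlier rounds sum as in Theorem 6.1. ∎

## 7 Related Work

**Graph sketching.** Ahn, Guha and McGregor [AGM12] introduced linear sketches for connectivity. With Bender et al. [BFJ+25] we share the use of a per-vertex summary as a tool for external-memory graph algorithms, and the batching of edges to pay for passes over it.

Keeping a few light edges per vertex is the basis of the earlier deterministic algorithms [MR99, ABT04, Alk10], and it appears in parallel algorithms such as [CHL01]. Greedily selecting disjoint neighborhoods in order of radius is a standard clustering step [LV92]. Our rows of centers resemble the pivots of Thorup and Zwick [TZ05], with bottleneck distance in place of path length.

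**Minimum spanning trees in other models.** Discarding edges covered by a sparse subgraph is the filtering idea of [KKT95]. Yao [Yao75] and Gabow et al. [GGST86] split adjacency lists into packets to avoid scanning every edge in every phase. Their vertices consume packets at different rates, which requires random access. Our batches interleave each list and are consumed by all vertices together.

Inverse-Ackermann bounds are known for deterministic MST in internal memory [Cha00] and for the work of deterministic parallel connectivity [CV91]. Our recursion has the familiar shape of such bounds [Tar75]. Those results do not give the same I/O bound by standard simulations, which pay an I/O for each random access or a sort for each parallel step.

## 8 Conclusion

We have shown that connected components and minimum spanning forests can be computed deterministically within an inverse-Ackermann factor of the sorting bound, and at the sorting bound whenever $E\ge V\log^*B$. The algorithm applies batches of edges to a table of thresholds. Because each batch is spread evenly through every adjacency list, most edges visit only one row of the table.

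Two questions remain. The first is whether the factor $\alpha$ can be removed when $E=O(V)$. It arises because an edge can be renamed once at every depth of the recursion. The second is whether a shallow version of the recursion is useful in practice. Our constants were chosen for the proofs and are very large.
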